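\documentclass[peerreview,a4paper,12pt]{IEEEtran}

\usepackage{amsthm,amsmath,amsfonts,amssymb}

\newtheorem{mycor}{Corollary}
\newtheorem{myprop}{Proposition}
\newtheorem{mythe}{Theorem}
\newtheorem{mylem}{Lemma}
\newtheorem{myrem}{Remark}

\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\sloppy

\title{Nonlocal Quantum Correlations That Yield No Key under Arbitrary Device-Independent Protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We prove that Bell nonlocality is not sufficient for device-independent quantum key distribution. This was known for standard protocols, in which the inputs of the devices are announced. Our result holds for arbitrary protocols: the inputs may be secret and chosen adaptively, the public discussion is unrestricted, and the parties may share an initial secret key. We exhibit nonlocal quantum correlations from which no protocol gains even one key bit, however many copies it uses. They include every correlation with binary inputs and outputs whose CHSH value exceeds $2$ by at most $1/313$ of its smallest probability, and they contain an open set in every bipartite Bell scenario. The attack is memoryless and leaves only classical information with the eavesdropper. It is analyzed by bounding the average pairwise fidelity of her channel by a matrix geometric mean, which is unchanged when the two key values of one party are exchanged.
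\end{abstract}

\section{Introduction}

Device-independent quantum key distribution (DIQKD) aims at producing a secret key with devices whose inner workings are not trusted \cite{Ekert,BHK,AcinDI}. The two parties choose inputs, record outputs and discuss in public. The resource at their disposal is therefore a \emph{box}, i.e., a conditional distribution of the two outputs given the two inputs. If the box admits a local hidden variable model, then an eavesdropper may hold a copy of the hidden variable and no key can be produced. Hence nonlocality is necessary for DIQKD, and it is a basic question whether it is also sufficient. The amount of nonlocality is not an obstacle by itself, since some boxes that are arbitrarily close to being local do yield a key \cite{WBC,FarkasSmall}.

Upper bounds on the key rate of a box were derived in \cite{KWW,AFL,CFH}. Farkas, Balanz\'o-Juand\'o, {\L}ukanowski, Ko{\l}ody\'nski and Ac\'in \cite{Farkas} then showed that nonlocality is not sufficient for \emph{standard} protocols, in which both parties announce their inputs. For such protocols, the boxes obtained by projective measurements on a two-qubit Werner state give no key up to visibility about $0.726$, whereas they can be nonlocal above $1/\sqrt2$. The eavesdropper of \cite{Farkas} mixes local strategies with a nonlocal one and processes her information according to the announced inputs. This leaves open the protocols that keep some inputs secret, which have been studied since the early days of the subject \cite{AGM,Scarani}, and the protocols that feed the output of one box into another. We are not aware of an earlier example of a nonlocal box that is useless for all protocols.

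Several related questions were settled recently. Pauwels, Gisin and Renner \cite{PGR} proved that bipartite bound information exists. Their proof uses a criterion of Gohari, G\"unl\"u and Kramer \cite{GGK}: there is no key if the eavesdropper is less noisy than some variable that makes the two parties conditionally independent. When the inputs are secret, this criterion can only hold for local boxes (see Remark \ref{remClassical}). Entangled states with zero distillable key were found in \cite{OpenAI}; see also \cite{DBH}. Such results do not apply to the boxes that violate the CHSH inequality, because every state producing one of them is distillable \cite{MasanesDist}.

In this paper, we show that nonlocality is not sufficient for arbitrary DIQKD protocols. Our method resembles the analysis of polar codes for classical-quantum channels by Nasser and Renes \cite{NasserRenes}. They control a channel built from many copies of a given one through its average pairwise fidelity, and they replace the scalar steps of the classical argument by matrix inequalities that survive tensor products and mixtures. We bound the same quantity, without the polarization recursion, for the channel from the key to the eavesdropper. The scalar step to be replaced is an exchange argument from classical key agreement \cite{OW,GGK}, and its matrix counterpart uses the geometric mean, whose trace was studied as a fidelity in \cite{Matsumoto}. The results of \cite{OpenAI,DBH} suggested looking for a certificate made of noncommuting local operators. The certificate is a second-moment bound on a linear estimator, and is in this respect similar to the signed lifts of \cite{ZhuWang,Hirche}. The attack itself is a convex combination attack, as in \cite{AGM,Farkas}.

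Section II fixes the notation. In section III we define fidelity certificates, prove the inequality that they imply for any number of copies, and give a way of constructing them. Section IV contains an explicit certificate for a box that violates the CHSH inequality. Arbitrary Bell scenarios are treated in section V. In section VI we show that no protocol extracts a key from a certified box.

\section{Preliminaries}

A scenario consists of finite input sets $\mathcal X,\mathcal Y$ and finite output sets $\mathcal A,\mathcal B$, each having at least two elements. An \emph{event} of Alice is a pair $s=(x,a)$, an event of Bob is a pair $t=(y,b)$, and a joint event is a pair $u=(s,t)$. Let $\mathcal V$ be the space of real arrays $p(u)=p(a,b|x,y)$ that are no-signaling, i.e., for which $\sum_a p(a,b|x,y)$ does not depend on $x$ and $\sum_b p(a,b|x,y)$ does not depend on $y$. A \emph{box} is a nonnegative $p\in\mathcal V$ with $\sum_{a,b}p(a,b|x,y)=1$.

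A box is \emph{quantum} if $p(s,t)=\Tr\big(\varrho\,(A_s\otimes B_t)\big)$ for a finite-dimensional state $\varrho$ and POVMs $\{A_{(x,a)}\}_a$ and $\{B_{(y,b)}\}_b$. A \emph{strategy} of a party is a function from its inputs to its outputs, and it \emph{produces} the events in the graph of this function. A pair $z$ of strategies, one for each party, defines a deterministic box $d_z$, where $d_z(s,t)=1$ if $s$ and $t$ are produced and $d_z(s,t)=0$ otherwise. The deterministic boxes span $\mathcal V$ \cite{PironioLift}. Their convex hull is the local polytope $\mathcal L$, and a box outside $\mathcal L$ is \emph{nonlocal}. Topological notions refer to the affine space spanned by the boxes.

For a classical channel $W$ with $q$ inputs, the average pairwise fidelity of \cite{NasserRenes} is
$$F(W)=\frac{1}{q(q-1)}\sum_{i\neq j}\sum_e\sqrt{W(e|i)W(e|j)}.$$
It is related to the mutual information $I(W)$ under a uniform input by \cite[Prop. 1(i)]{NasserRenes}:
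\begin{equation}
\label{eqIF}
I(W)\geq\log\frac{q}{1+(q-1)F(W)}.
\end{equation}

\subsection{The matrix geometric mean}

Inner products are antilinear in their first argument. The geometric mean of two positive definite matrices is
$$A\#B=A^{\frac12}\big(A^{-\frac12}BA^{-\frac12}\big)^{\frac12}A^{\frac12}.$$
We need the following standard properties \cite[Ch. 4]{Bhatia}.

\begin{myprop}
\label{propMean}
We have:
\begin{itemize}
\item[(i)] $A\#B$ is the largest Hermitian matrix $X$ such that $\begin{pmatrix}A&X\\X&B\end{pmatrix}\geq0$.
\item[(ii)] $A\#B=B\#A$.
\item[(iii)] $(A\otimes A')\#(B\otimes B')=(A\#B)\otimes(A'\#B')$, and the same holds for direct sums.
\item[(iv)] $\langle v,(A\#B)v\rangle\leq\sqrt{\langle v,Av\rangle\langle v,Bv\rangle}$ for every vector $v$.
\end{itemize}
\end{myprop}
\begin{proof}
See Appendix \ref{appMean}.
\end{proof}

\section{Fidelity certificates}

A \emph{decomposition} of a box $p$ is a finite sum $p=\sum_zp_z$ in which every $p_z$ is a positive multiple of a quantum box. It describes an attack. Independently for each copy, Eve draws a label $z$ with probability equal to the weight of $p_z$, prepares devices that implement the corresponding box, and remembers $z$. Each copy then behaves exactly as $p$.

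A \emph{certificate} for the decomposition consists of a finite-dimensional Hilbert space $\mathcal H=\bigoplus_k\mathcal H_A^k\otimes\mathcal H_B^k$, operators
$$M_{(s,t)}=\bigoplus_kA_s^k\otimes B_t^k,\qquad A_s^k\geq0,\quad B_t^k\geq0,$$
and vectors $\Omega,\ell_z\in\mathcal H$ such that for all $u$ and $z$:
\begin{itemize}
\item[(C1)] $\langle\Omega,M_u\Omega\rangle=p(u)$.
\item[(C2)] $\langle\Omega,\ell_z\rangle=1$.
\item[(C3)] $\displaystyle\sum_zp_z(u)\,\ell_z\ell_z^\dagger\leq M_u$.
\end{itemize}
No normalization is imposed on $\Omega$ or on the operators. They only serve the analysis, and need not describe the devices that Eve prepares. We write $\mathcal C$ for the set of boxes that have a decomposition with a certificate. Every box in $\mathcal C$ is quantum, being a mixture of quantum boxes.

\begin{myprop}
\label{propClosure}
The set $\mathcal C$ is convex and contains $\mathcal L$. Moreover, if $p\in\mathcal C$ and $p'$ is obtained from one copy of $p$ by local randomized processing of the inputs and outputs, then $p'\in\mathcal C$.
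\end{myprop}
\begin{proof}
A deterministic box $d_z$ is certified by $\mathcal H=\mathbb C$, $M_u=d_z(u)$ and $\Omega=\ell_z=1$. For a mixture $\lambda p+(1-\lambda)p'$, take the operators $\lambda M_u\oplus(1-\lambda)M_u'$, the vector $\Omega\oplus\Omega'$, and the vectors $\ell_z\oplus0$ and $0\oplus\ell'_{z'}$. This proves the first claim.

A local processing has the form $p'(s',t')=\sum_{s,t}\kappa_A(s',s)\kappa_B(t',t)p(s,t)$ with $\kappa_A,\kappa_B\geq0$, and it maps quantum boxes to quantum boxes. Apply it to each $p_z$, replace $A^k$ and $B^k$ by $\sum_s\kappa_A(s',s)A_s^k$ and $\sum_t\kappa_B(t',t)B_t^k$, and keep the vectors.
\end{proof}

The next proposition is the reason for the definition. In section VI, the functions $f_i$ and $g_j$ will describe the executions in which Alice and Bob obtain the keys $i$ and $j$.

\begin{myprop}
\label{propSwap}
Let $p=\sum_zp_z$ have a certificate and let $n\geq1$. Let $f_0,f_1$ be nonnegative functions of $s^n$, and let $g_0,g_1$ be nonnegative functions of $t^n$. Define
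$$P_{ij}(z^n)=\sum_{s^n,t^n}f_i(s^n)g_j(t^n)\prod_{l=1}^np_{z_l}(s_l,t_l),\qquad P_{ij}=\sum_{z^n}P_{ij}(z^n).$$
We have:
\begin{equation}
\label{eqSwap}
\sum_{z^n}\sqrt{P_{00}(z^n)P_{11}(z^n)}\leq\sqrt{P_{01}P_{10}}.
\end{equation}
\end{myprop}
\begin{proof}
If $0\leq X\leq Y$ and $0\leq X'\leq Y'$, then $X\otimes X'\leq Y\otimes Y'$. Hence the operators $\bigotimes_lM_{u_l}$ and the vectors $\Omega^{\otimes n}$ and $\bigotimes_l\ell_{z_l}$ satisfy (C1)--(C3) for $n$ copies. These operators are again direct sums of products of an operator depending on $s^n$ and an operator depending on $t^n$. We may therefore assume that $n=1$.

For $\eta>0$, define the positive definite operators
$$\bar A_i^k=\eta I+\sum_sf_i(s)A_s^k,\qquad \bar B_j^k=\eta I+\sum_tg_j(t)B_t^k,\qquad W_{ij}=\bigoplus_k\bar A_i^k\otimes\bar B_j^k.$$
By (C3) we have $W_{ij}\geq\sum_zP_{ij}(z)\ell_z\ell_z^\dagger$, and by (C1) we have $\langle\Omega,W_{ij}\Omega\rangle\to P_{ij}$ as $\eta\to0$. Put $b_z=\sqrt{P_{00}(z)P_{11}(z)}$ and $X=\sum_zb_z\ell_z\ell_z^\dagger$. Then
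$$\begin{pmatrix}W_{00}&X\\X&W_{11}\end{pmatrix}\geq\sum_z\begin{pmatrix}P_{00}(z)&b_z\\b_z&P_{11}(z)\end{pmatrix}\otimes\ell_z\ell_z^\dagger\geq0.$$
Therefore,
$$X\stackrel{(a)}{\leq}W_{00}\#W_{11}\stackrel{(b)}{=}\bigoplus_k(\bar A_0^k\#\bar A_1^k)\otimes(\bar B_0^k\#\bar B_1^k)\stackrel{(c)}{=}W_{01}\#W_{10},$$
where (a) follows from Proposition \ref{propMean}(i), (b) from (iii), and (c) from (ii) and (iii). Now (C2) and Proposition \ref{propMean}(iv) give
$$\sum_zb_z=\langle\Omega,X\Omega\rangle\leq\sqrt{\langle\Omega,W_{01}\Omega\rangle\langle\Omega,W_{10}\Omega\rangle}.$$
Letting $\eta\to0$ completes the proof.
\end{proof}

\begin{myrem}
\label{remClassical}
The criterion of \cite{GGK,PGR} cannot play the role of the certificate. Let the inputs be uniform and secret. Suppose that a finite variable $J$ makes $s$ and $t$ conditionally independent, and that Eve's channel from $u$ is less noisy than the channel from $u$ to $J$. Each array $m_j(u)=p(u)\mathbb P(J=j|u)$ is then a product of a function of $s$ and a function of $t$. Given $(y,b)$, Eve's information is independent of $x$ by no-signaling, so the same is true of $J$. The same holds with the parties exchanged, and hence $m_j\in\mathcal V$. A nonnegative product array in $\mathcal V$ is a multiple of a local box, so $p=\sum_jm_j$ is local. This covers in particular every $J$ obtained by processing Eve's information.
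\end{myrem}

\subsection{Construction of certificates}

Let $\mathcal Z$ be a set of pairs of strategies. We regard it as the edge set of a bipartite graph whose nodes are the strategies. For every joint event $u$, define
$$E_u=\{z\in\mathcal Z:\;d_z(u)=1\}.$$
Let $G_u$ be the graph formed by the edges in $E_u$ and their endpoints, and let $\deg_u(j)$ be the number of these edges at a node $j$. For $c\in\mathbb C^{E_u}$, define
$$D_u(c)=\frac12\sum_{j\in G_u}\Bigg(\sum_{\substack{z\in E_u,\\z\ni j}}|c_z|^2-\frac1{\deg_u(j)}\bigg|\sum_{\substack{z\in E_u,\\z\ni j}}c_z\bigg|^2\Bigg).$$
This Hermitian form is nonnegative. It vanishes exactly when $c$ is constant on each connected component of $G_u$.

Given positive definite operators $N_{(s,t)}=A_s\otimes B_t$ and a unit vector $\psi$, we also define the seminorm
$$\|k\|_u=\sup\big\{|\langle k,X\rangle|:\;\langle\psi,X\rangle=0,\;\langle X,N_uX\rangle\leq1\big\}.$$
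Its square is a Hermitian form in $k$, and it does not depend on the component of $k$ along $\psi$.

\begin{mylem}
\label{lemBuild}
Let $r$ be a quantum box and let $\theta,\nu>0$. Let $(k_z)_{z\in\mathcal Z}$ be vectors such that the numbers $\gamma_z=\langle\psi,k_z\rangle$ are real and greater than $-\nu$. Assume that for every $u$,
\begin{equation}
\label{eqLinear}
N_u\psi=\theta\,r(u)\,\psi+\sum_{z\in E_u}k_z,
\end{equation}
and that for every $u$ and every $c\in\mathbb C^{E_u}$,
\begin{equation}
\label{eqQuadratic}
\bigg\|\sum_{z\in E_u}c_zk_z\bigg\|_u^2\leq\nu D_u(c)+\sum_{z\in E_u}\gamma_z|c_z|^2.
\end{equation}
Then $\theta r+\sum_{z\in\mathcal Z}(\nu+\gamma_z)d_z$ is a positive multiple of a box in $\mathcal C$.
\end{mylem}
\begin{proof}
See Appendix \ref{appBuild}.
\end{proof}

The term $\nu D_u$ has a simple origin. Eve knows both strategies in a pair $z$, whereas either one of them already makes Alice and Bob independent. The lemma spends this surplus of information on the nonlocal component $r$.

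\section{Certificates for the CHSH scenario}

In this section all inputs and outputs are bits. We label the events by elements of $\mathbb Z_8$, with $s=2x+4a$ for Alice and $t=2y+4b+1$ for Bob. A joint event is \emph{winning} if $t-s=\pm1$ and \emph{losing} if $t-s=\pm3$. The CHSH value $S(p)$ is the sum of $p$ over the winning events minus its sum over the losing events. Local boxes satisfy $S(p)\leq2$.

Let $\sigma_1,\sigma_3$ be the real Pauli matrices and let $R(\vartheta)=\cos\vartheta\,\sigma_3+\sin\vartheta\,\sigma_1$. For $0\leq v\leq1$, define
$$p_v(s,t)=\frac14\Big(1+v\cos\frac{(t-s)\pi}4\Big).$$
This box is obtained from the Werner state $v|\Phi^+\rangle\langle\Phi^+|+(1-v)I/4$ when Alice measures $R(0)$ or $R(\pi/2)$ and Bob measures $R(\pi/4)$ or $R(3\pi/4)$. We have $S(p_v)=2\sqrt2\,v$. Put
$$v_0=\frac{2}{2\sqrt2},\qquad v^*=\frac{2.0004}{2\sqrt2}.$$

\begin{mythe}
\label{theCHSH}
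The nonlocal box $p_{v^*}$ belongs to $\mathcal C$. Moreover, $\mathcal C$ contains every box $p$ satisfying
$$2<S(p)\leq2+\frac1{313}\min_up(u).$$
\end{mythe}
\begin{proof}
For $j\in\mathbb Z_8$, let node $j$ be the strategy that produces the events $j-1$ and $j+1$. It belongs to Alice if $j$ is odd and to Bob if $j$ is even. For $z\in\mathbb Z_8$, let edge $z$ join the nodes $z$ and $z+1$. Thus $d_z(s,t)=1$ exactly when $s,t\in\{z-1,z,z+1,z+2\}$. Each winning event lies in three of these eight boxes and each losing event lies in one, so $\sum_zd_z=8p_{v_0}$.

We will apply Lemma \ref{lemBuild} to this graph. Define the constants
$$\tau=1.005,\qquad w=\frac\tau{\sqrt2},\qquad\alpha=\sqrt w,\qquad\rho=4\alpha\sin\frac\pi8,\qquad\delta=\frac{\tau-1}{\sqrt2-1}.$$
Note that $w=\delta+(1-\delta)v_0$, and hence $p_w=\delta p_1+(1-\delta)p_{v_0}$. Identify $\mathbb C^2\otimes\mathbb C^2$ with the $2\times2$ matrices, with inner product $\frac12\Tr X^\dagger Y$, and put $\Gamma=\sigma_3\sigma_1$. Take
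\begin{align*}
N_{(s,t)}X&=2\big(I+\alpha R(s\pi/4)\big)\,X\,\big(I+\alpha R(t\pi/4)\big),\\
k_z&=(1-\delta)I+\rho\,R\big((2z+1)\pi/8\big)-(-1)^z\tau\,\Gamma,
\end{align*}
together with $\psi=I$, $r=p_1$, $\theta=8\delta$ and $\nu=24$. Since $\alpha<1$, each $N_u$ is a tensor product of two positive definite matrices. We have $\gamma_z=1-\delta$.

These data are covariant under two orthogonal conjugations. The first maps $R(\vartheta)$ to $R(\vartheta+\pi/2)$, fixes $\Gamma$, and adds $2$ to $s$, $t$ and $z$. The second maps $R(\vartheta)$ to $R(-\vartheta)$ and $\Gamma$ to $-\Gamma$, and sends $(s,t,z)$ to $(-s,-t,-z-1)$. It is therefore enough to consider $u=(0,1)$ and $u=(0,3)$, for which
$$E_{(0,1)}=\{-1,0,1\},\qquad E_{(0,3)}=\{1\}.$$
For these two events, put $\phi=t\pi/8$. The matrices $I$, $R(\phi)$, $R(\phi+\pi/2)$, $\Gamma$ form an orthonormal basis.

We first check \eqref{eqLinear}. From $R(\vartheta)R(\vartheta')=\cos(\vartheta'-\vartheta)I+\sin(\vartheta'-\vartheta)\Gamma$ we get
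$$N_u\psi=8p_w(u)\,I+4\alpha\cos\phi\;R(\phi)+\tau\,\Gamma.$$
The coefficient of $I$ equals $8\delta p_1(u)+(1-\delta)|E_u|$, and the coefficient of $\Gamma$ in $\sum_{z\in E_u}k_z$ is $\tau$ in both cases. The remaining part of this sum is $(1+\sqrt2)\rho R(\phi)$ if $t=1$, and $\rho R(\phi)$ if $t=3$. Both are equal to $4\alpha\cos\phi\,R(\phi)$, because $\cot\frac\pi8=1+\sqrt2$. This proves \eqref{eqLinear}.

We now check \eqref{eqQuadratic}. All the data are real, so it suffices to consider real vectors. For $X=\xi_1R(\phi)+\xi_2R(\phi+\pi/2)+\xi_3\Gamma$, multiplying out the Pauli matrices gives
$$\frac12\langle X,N_uX\rangle=(1+w)\xi_1^2+(1-w)\xi_2^2+(1-w\cos2\phi)\xi_3^2+4\alpha\sin\phi\;\xi_1\xi_3.$$
The block of this form on $(\xi_1,\xi_3)$ has determinant $(1-w)(1+w\cos2\phi)$. Hence, if $k$ has coordinates $y_1,y_2,y_3$ along the same three matrices,
\begin{equation}
\label{eqNorm}
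\|k\|_u^2=\frac{y_2^2}{2(1-w)}+\frac{(1-w\cos2\phi)y_1^2-4\alpha\sin\phi\;y_1y_3+(1+w)y_3^2}{2(1-w)(1+w\cos2\phi)}.
\end{equation}
Numerically, $w=0.7106423\ldots$, $\rho^2=1.6651385\ldots$ and $1-\delta=0.9879289\ldots$.

For $u=(0,3)$ there is a single edge, with $(y_1,y_2,y_3)=(\rho,0,\tau)$. We obtain
$$\|k_1\|_u^2=\frac{(1+\tau/2)\rho^2-4\tau^2+(1+w)\tau^2}{2(1-w)(1-\tau/2)}<0.66<1-\delta,$$
which is \eqref{eqQuadratic} for this event.

For $u=(0,1)$, write $(c_{-1},c_0,c_1)=(h_1-h_3,\;h_1+h_2,\;h_1+h_3)$. We have:
\begin{align*}
D_u(c)&=\frac{(c_{-1}-c_0)^2+(c_1-c_0)^2}4=\frac{h_2^2+h_3^2}2,\\
\sum_zc_z^2&=3h_1^2+2h_1h_2+h_2^2+2h_3^2.
\end{align*}
The vector $\sum_zc_zk_z$ has coordinates
$$y_1=\rho\big((1+\sqrt2)h_1+h_2\big),\qquad y_2=\sqrt2\rho h_3,\qquad y_3=\tau(h_1-h_2).$$
By \eqref{eqNorm}, the left and right sides of \eqref{eqQuadratic} are respectively
\begin{align*}
&2.8935\,h_1^2+3.3478\,h_1h_2+4.8644\,h_2^2+5.7546\,h_3^2,\\
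&2.9638\,h_1^2+1.9759\,h_1h_2+12.9879\,h_2^2+13.9759\,h_3^2,
\end{align*}
where each coefficient is correct to within $10^{-4}$. The right side thus exceeds the left side by at least
$$0.07\,h_1^2-1.4\,|h_1h_2|+8\,h_2^2+8\,h_3^2=0.07\,(|h_1|-10|h_2|)^2+h_2^2+8h_3^2\geq0.$$

Lemma \ref{lemBuild} now shows that $8\delta p_1+8(25-\delta)p_{v_0}$ is a multiple of a box in $\mathcal C$. This box is $p_v$ with $v=v_0+(w-v_0)/25$. Its CHSH value is $2+2(\tau-1)/25=2.0004$, so $v=v^*$.

For the second claim, let $p_{\mathrm{PR}}$ be the box that equals $\frac12$ on the winning events and $0$ on the losing events. Let $u_z$ be the unique losing event with $d_z(u_z)=1$. The events $u_z$ are distinct, so $p_{\mathrm{PR}}$ and the eight boxes $d_z$ form a basis of the nine-dimensional space $\mathcal V$. Since $S(d_z)=2$ and $S(p_{\mathrm{PR}})=4$, every box satisfies
$$p=\frac{S(p)-2}2\,p_{\mathrm{PR}}+\sum_zp(u_z)d_z.$$
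With $\lambda=(S(p)-2)/0.0004$, it follows that
$$p=\lambda p_{v^*}+\sum_z\big(p(u_z)-\lambda p_{v^*}(u_z)\big)d_z.$$
We have $p_{v^*}(u_z)<\frac18$, and the hypothesis gives $0<\lambda\leq8\min_up(u)$. This is therefore a convex combination, and $p\in\mathcal C$ by Proposition \ref{propClosure}.
\end{proof}

CHSH-based protocols usually give Bob additional measurements that are aligned with those of Alice \cite{AcinDI,Schwonnek}. Let $\tilde p_v$ be the box obtained from the same Werner state when Bob can also measure $R(0)$ and $R(\pi/2)$.

\begin{mycor}
\label{corKeyBasis}
If $2<2\sqrt2\,v\leq2.0002$, then $\tilde p_v$ is nonlocal and belongs to $\mathcal C$.
\end{mycor}
\begin{proof}
The box is nonlocal because its restriction $p_v$ is. Since $\tilde p_0$ is local and $\mathcal C$ is convex, we may assume that $v=(v_0+v^*)/2$. We extend two boxes to Bob's new inputs:
\begin{itemize}
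\item In $p_{v^*}$, Bob simulates $R(\vartheta)$ by one of $R(\vartheta\pm\pi/4)$ chosen uniformly, where $R(-\pi/4)=-R(3\pi/4)$. The correlator with Alice's measurement $R(\vartheta)$ is $v^*/\sqrt2$.
\item In $p_{v_0}=\frac18\sum_zd_z$, Bob outputs a noisy copy of the answer of Alice's strategy to $R(\vartheta)$. The noise is chosen so that the correlator is $2v-v^*/\sqrt2\in(0,1)$.
\end{itemize}
In both cases the marginals are uniform and the correlator with Alice's other measurement is zero. The average of the two extensions is thus $\tilde p_v$. The first is a local processing of $p_{v^*}$ and the second is local, so Proposition \ref{propClosure} applies.
\end{proof}

\section{Certificates for arbitrary scenarios}

Let $\mathcal F$ be a facet of $\mathcal L$ and let $\mathcal Z$ be the set of pairs $z$ with $d_z\in\mathcal F$. We say that $\mathcal F$ is \emph{connected} if all the graphs $G_u$ are connected. We write the corresponding Bell inequality in homogeneous form, as $\beta(p)=\sum_u\beta_up(u)\geq0$.

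\begin{mythe}
\label{theGeneral}
In every scenario, $\mathcal C$ contains a nonempty open set of nonlocal boxes. Moreover, if a facet $\mathcal F$ is connected and its inequality is violated by some quantum box, then $\mathcal C$ contains a neighborhood of every point in the relative interior of $\mathcal F$.
\end{mythe}
\begin{proof}
Extend $p_{v^*}$ to the given scenario by treating every additional input as input $0$ and never using the additional outputs. This gives a nonlocal box $p^*\in\mathcal C$. If $\mathcal O$ is the interior of $\mathcal L$ and $\lambda>0$ is small, then $(1-\lambda)p^*+\lambda\mathcal O$ is an open subset of $\mathcal C$ that is disjoint from $\mathcal L$.

For the second claim, we first find a box in $\mathcal C$ with $\beta<0$. Let $r$ be a quantum box with $\beta(r)<0$, and let $A_s,B_t$ be POVM elements that realize it. For $0\leq\eta\leq1$, define
$$N_{(s,t)}^\eta=\Big(\eta A_s+\frac{1-\eta}{|\mathcal A|}I\Big)\otimes\Big(\eta B_t+\frac{1-\eta}{|\mathcal B|}I\Big),$$
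and let $\lambda(\eta)$ be the smallest eigenvalue of $\sum_u\beta_uN_u^\eta$. This function is continuous. We have $\lambda(1)<0$, and $\lambda(0)>0$ because the uniform box is interior to $\mathcal L$. Let $\eta_0<1$ be its largest zero. If $\eta>\eta_0$ is close enough to $\eta_0$, then
$$0<\theta:=\frac{\lambda(\eta)}{\beta(r)}<\kappa:=\frac{(1-\eta)^2}{|\mathcal A||\mathcal B|}.$$
Fix such an $\eta$ and write $N_u=N_u^\eta$, so that $N_u\geq\kappa I$. Let $\psi$ be a unit eigenvector for $\lambda(\eta)$.

Every coordinate of the vector-valued array $u\mapsto N_u\psi-\theta r(u)\psi$ is no-signaling and is annihilated by $\beta$. Since $\mathcal F$ is a facet, the boxes $(d_z)_{z\in\mathcal Z}$ span $\mathcal V\cap\ker\beta$. Hence there are vectors $k_z$ satisfying \eqref{eqLinear}. The coordinate along $\psi$ is real, so they can be chosen with $\gamma_z$ real.

Fix $u$, and consider the Hermitian form
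$$Q_u(c)=\sum_{z\in E_u}\gamma_z|c_z|^2-\bigg\|\sum_{z\in E_u}c_zk_z\bigg\|_u^2.$$
If $\langle\psi,X\rangle=0$, the Cauchy--Schwarz inequality for the positive operator $N_u-\kappa I$ gives
$$|\langle N_u\psi,X\rangle|^2=|\langle\psi,(N_u-\kappa I)X\rangle|^2\leq\big(\langle\psi,N_u\psi\rangle-\kappa\big)\langle X,N_uX\rangle.$$
Using \eqref{eqLinear}, we find that on the all-ones vector,
$$Q_u(\mathbf 1)=\langle\psi,N_u\psi\rangle-\theta r(u)-\|N_u\psi\|_u^2\geq\kappa-\theta>0.$$
Since $G_u$ is connected, $D_u$ vanishes only on multiples of $\mathbf 1$. It is therefore bounded away from zero on the compact set of unit vectors where $Q_u\leq0$. Thus $\nu D_u+Q_u\geq0$ for all large $\nu$. There are finitely many events, so Lemma \ref{lemBuild} applies for some $\nu$. The resulting box $p^*\in\mathcal C$ has $\beta(p^*)<0$, because $\theta\beta(r)<0$ and $\beta(d_z)=0$ for $z\in\mathcal Z$.

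Now let $p$ be a box close enough to a point $p^\circ$ in the relative interior of $\mathcal F$. All the other facet inequalities are strict near $p^\circ$. If $\beta(p)\geq0$, then $p$ is local. Otherwise, put $\lambda=\beta(p)/\beta(p^*)$. The array $(p-\lambda p^*)/(1-\lambda)$ is close to $p^\circ$ and is annihilated by $\beta$, so it lies in $\mathcal F$. In both cases $p\in\mathcal C$.
\end{proof}

\begin{mycor}
\label{corFacets}
The second claim of Theorem \ref{theGeneral} applies to all liftings \cite{PironioLift} of the CHSH inequality and to the CGLMP inequalities \cite{CGLMP}. In particular, if one party has two inputs and binary outputs, it applies to every facet other than the positivity facets.
\end{mycor}
\begin{proof}
These inequalities define facets \cite{PironioLift,MasanesFacet} and have quantum violations. It remains to check that they are connected.

A lifted CHSH inequality uses two inputs of each party and groups the outputs of each of these inputs into two nonempty classes. Every strategy thus projects onto a node of the $8$-cycle of section IV, and two strategies are adjacent exactly when their projections are. The strategies that produce a given event project either onto all four nodes of their party or onto two nodes at distance two. The edges of $G_u$ therefore project onto the whole cycle or onto a path with one, three or four edges. Each of these edges lifts to a complete bipartite graph, so $G_u$ is connected.

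With $d$ outputs, the CGLMP inequality can be written as
$$\mathbb E[a_0-b_0]+\mathbb E[b_0-a_1]+\mathbb E[a_1-b_1]+\mathbb E[b_1-a_0-1]\geq d-1,$$
where brackets denote residues in $\{0,\ldots,d-1\}$. A deterministic box is on the facet when its four residues sum to $d-1$. An event fixes two cyclically consecutive variables and hence one residue. The other three residues range over all nonnegative triples with a given sum. Moving one unit between consecutive entries of the triple changes the strategy of only one party, and such moves connect all the triples.

The last assertion holds because, in such a scenario, every facet other than the positivity facets is a lifted CHSH inequality \cite{PironioAll}.
\end{proof}

\section{Attack on arbitrary protocols}

Let $p\in\mathcal C$, and let Eve use the attack given by a certified decomposition $p=\sum_zp_z$. We write $Z^n$ for her labels.

\subsection{Protocols}

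Alice and Bob have $n$ copies of a box, private randomness and an authenticated public channel. They also share an initial secret $K_0$ that is independent of the boxes and takes at most $m$ values. The case $m=1$ corresponds to having no initial secret.

They act in turns, for an arbitrary finite number of rounds. In each turn, the active party may query its side of any boxes that it has not yet queried, and then sends a public message. The choice of each box, each input and each message may depend on everything that this party has seen. In particular, the two parties need not use the boxes in the same order. At the end, the public transcript $T$ determines whether they accept or abort, and they output keys $K_A,K_B\in\{1,\ldots,q\}$. Let $P_{\mathrm{acc}}$ be the probability that they accept.

We use the usual notion of security. Conditioned on acceptance, let $\Delta$ be the trace distance between the actual state of the keys and Eve's information, and the ideal state in which the two keys are equal, uniform and independent of her information. The protocol is \emph{$\epsilon$-secure} if $P_{\mathrm{acc}}\,\Delta\leq\epsilon$ for all quantum devices.

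\begin{mylem}
\label{lemFactor}
For every value $\omega$ of $(K_0,T)$, there are nonnegative functions $f_{\omega,i}$ and $g_{\omega,j}$ such that
$$\mathbb P\big((K_0,T)=\omega,\,K_A=i,\,K_B=j,\,Z^n=z^n\big)=\sum_{s^n,t^n}f_{\omega,i}(s^n)g_{\omega,j}(t^n)\prod_{l=1}^np_{z_l}(s_l,t_l).$$
\end{mylem}
\begin{proof}
See Appendix \ref{appFactor}.
\end{proof}

\subsection{Fidelity of the eavesdropper's channel}

Assume that $P_{\mathrm{acc}}>0$, and condition all probabilities on acceptance. This discards some values of $\omega$ and multiplies the remaining probabilities by a constant, so the form in Lemma \ref{lemFactor} is preserved. Write $P_{ij}(\omega,z^n)$ for these probabilities and $P_{ij}(\omega)$ for their sum over $z^n$. Let $P_e=\mathbb P(K_A\neq K_B)$. We have:
\begin{equation}
\label{eqFid}
\sum_{i\neq j}\sum_{\omega,z^n}\sqrt{P_{ii}(\omega,z^n)P_{jj}(\omega,z^n)}\stackrel{(a)}{\leq}\sum_{i\neq j}\sum_\omega\sqrt{P_{ij}(\omega)P_{ji}(\omega)}\stackrel{(b)}{\leq}P_e,
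\end{equation}
where (a) is Proposition \ref{propSwap} and (b) is the inequality between the geometric and arithmetic means.

To interpret this bound, suppose that there is no initial secret and that the key is uniform when the parties agree on it. Let $W$ be the channel from the agreed key to $(T,Z^n)$. Equation \eqref{eqFid} says that $(q-1)F(W)\leq P_e/(1-P_e)$, and \eqref{eqIF} then gives
$$I(W)\geq\log q+\log(1-P_e).$$
Thus Eve's channel is almost perfect whenever the protocol is reliable, no matter how large $n$ and $q$ are.

\subsection{Performance of the attack}

We return to the general case. Let $\hat K(\omega,z^n)$ be a value of $i$ that maximizes $P_{ii}(\omega,z^n)$. For every $(\omega,z^n)$, we have
$$\sum_{i\neq\hat K}P_{ii}(\omega,z^n)\leq\sum_{i<j}\sqrt{P_{ii}(\omega,z^n)P_{jj}(\omega,z^n)}.$$
Summing and using \eqref{eqFid}, we get
\begin{equation}
\label{eqGuess}
\mathbb P\big(K_A=K_B\neq\hat K\big)\leq\frac{P_e}2.
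\end{equation}

Eve does not know $K_0$, but she can compute $\hat K$ for each of its values. This gives a list of at most $m$ keys that depends only on $(T,Z^n)$. Consider the event that $K_A=K_B$ and that this key is missing from the list. By \eqref{eqGuess} its probability is at most $P_e/2$, whereas in the ideal state its probability is at least $1-m/q$. We also have $P_e\leq\Delta$, because the ideal keys are equal. Therefore,
$$1-\frac mq\leq\Delta+\frac{P_e}2\leq\frac32\Delta.$$
Finally, the attack reproduces $n$ independent copies of $p$ exactly, so $P_{\mathrm{acc}}$ is the same as with honest devices. This establishes our main result.

\begin{mythe}
\label{theMain}
Let $p\in\mathcal C$. Consider an arbitrary $\epsilon$-secure protocol whose initial secret takes at most $m$ values and whose output key takes $q$ values. If it accepts with probability $P_{\mathrm{acc}}$ when run on independent copies of $p$, then
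$$\epsilon\geq\frac23\Big(1-\frac mq\Big)P_{\mathrm{acc}},$$
regardless of the number of copies. In particular, a protocol that gains at least one bit has $\epsilon\geq P_{\mathrm{acc}}/3$, and the device-independent key rate of $p$ is zero. This applies to the nonlocal quantum boxes of Theorems \ref{theCHSH} and \ref{theGeneral} and of Corollaries \ref{corKeyBasis} and \ref{corFacets}.
\end{mythe}

\section{Conclusion}

Bell nonlocality does not guarantee a device-independent key, even when the inputs are secret and the boxes are wired together arbitrarily. Counterexamples fill an open set in every bipartite scenario, and they include noisy versions of the correlations used in the usual CHSH-based protocols. The attack is also available to a no-signaling eavesdropper, so the conclusion holds in that model as well.

A limitation of our results is that the explicit region is thin. For the Werner correlations it extends to CHSH value $2.0004$, or $2.0002$ with the additional key measurements. The bounds of \cite{Farkas} cover a much wider range, but only for standard protocols. Determining the threshold for arbitrary protocols remains open.

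We also do not know whether the connectivity assumption in Theorem \ref{theGeneral} is needed. Finally, our results concern boxes rather than states. It would be interesting to find a nonlocal state for which every choice of measurements gives a box in $\mathcal C$.

\appendices

\section{Proof of Proposition \ref{propMean}}
\label{appMean}

Put $Y=A^{-\frac12}XA^{-\frac12}$ and $C=A^{-\frac12}BA^{-\frac12}$. By taking a Schur complement, the block matrix in (i) is positive semi-definite if and only if $Y^2\leq C$. Since the square root is operator monotone, this implies $Y\leq|Y|\leq C^{\frac12}$. The choice $Y=C^{\frac12}$ is feasible, which proves (i). The condition in (i) is symmetric in $A$ and $B$, which proves (ii). Property (iii) follows from the defining formula. For (iv), take $X=A\#B$ and evaluate the block matrix on the vectors $(v,0)$ and $(0,v)$. The resulting $2\times2$ matrix is positive semi-definite, so its determinant is nonnegative.

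\section{Proof of Lemma \ref{lemBuild}}
\label{appBuild}

Conditions (C1)--(C3) are unchanged when all the $p_z$ and all the $M_u$ are multiplied by the same positive constant. We may thus work with the unnormalized decomposition
$$p=\theta r+\sum_{z\in\mathcal Z}\mu_zd_z,\qquad\mu_z=\nu+\gamma_z>0.$$

The space $\mathcal H$ has one one-dimensional summand $\mathbb Ce_j$ for each node $j$, together with the space on which the $N_u$ act. Define
$$M_u=\Big(\sum_j\frac\nu2\deg_u(j)\,e_je_j^\dagger\Big)\oplus N_u,$$
where $\deg_u(j)=0$ if $j\notin G_u$. If $j$ is a strategy of Alice, then $\deg_{(s,t)}(j)$ is the indicator that $j$ produces $s$, multiplied by the number of neighbors of $j$ that produce $t$. The same holds for Bob with $s$ and $t$ exchanged. Hence $M_u$ has the required product form on each summand. Define
$$\Omega=\Big(\sum_je_j\Big)\oplus\psi,\qquad\ell_*=0\oplus\psi,\qquad\ell_z=\frac1{\mu_z}\Big(\frac\nu2(e_j+e_{j'})\oplus k_z\Big),$$
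where $\ell_*$ is the vector of the component $\theta r$, and $j,j'$ are the endpoints of $z$. Condition (C2) holds by the definition of $\mu_z$. Equation \eqref{eqLinear} gives
\begin{equation}
\label{eqMOmega}
M_u\Omega=\theta r(u)\ell_*+\sum_{z\in E_u}\mu_z\ell_z,
\end{equation}
and taking the inner product with $\Omega$ gives (C1).

For (C3), we must show that the Hermitian operator
$$\Lambda_u=M_u-\theta r(u)\ell_*\ell_*^\dagger-\sum_{z\in E_u}\mu_z\ell_z\ell_z^\dagger$$
is positive semi-definite. By \eqref{eqMOmega} and (C2), we have $\Lambda_u\Omega=0$. After subtracting a multiple of $\Omega$, it is therefore enough to test vectors $v=\big(\sum_jv_je_j\big)\oplus X$ with $\langle\psi,X\rangle=0$. For such a vector, $\langle\ell_*,v\rangle=0$. Put
$$c_z=\langle\ell_z,v\rangle,\qquad\Sigma=\sum_{z\in E_u}\mu_z|c_z|^2,\qquad C_j=\sum_{\substack{z\in E_u,\\z\ni j}}c_z,\qquad k=\sum_{z\in E_u}c_zk_z.$$
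Then $\langle v,\Lambda_uv\rangle=\langle v,M_uv\rangle-\Sigma$, and
$$\Sigma=\Big\langle\sum_{z\in E_u}\mu_zc_z\ell_z,\;v\Big\rangle=\frac\nu2\sum_{j\in G_u}\overline{C_j}\,v_j+\langle k,X\rangle.$$
Therefore,
\begin{align*}
\Sigma^2&\stackrel{(a)}{\leq}\bigg(\frac\nu2\sum_{j\in G_u}\frac{|C_j|^2}{\deg_u(j)}+\|k\|_u^2\bigg)\bigg(\frac\nu2\sum_{j\in G_u}\deg_u(j)|v_j|^2+\langle X,N_uX\rangle\bigg)\\
&\stackrel{(b)}{=}\bigg(\nu\sum_{z\in E_u}|c_z|^2-\nu D_u(c)+\|k\|_u^2\bigg)\langle v,M_uv\rangle\stackrel{(c)}{\leq}\Sigma\cdot\langle v,M_uv\rangle,
\end{align*}
where (a) follows from the definition of $\|k\|_u$ and the Cauchy--Schwarz inequality, (b) follows from the definition of $D_u$ and the fact that every edge has two endpoints, and (c) follows from \eqref{eqQuadratic}. We conclude that $\Sigma\leq\langle v,M_uv\rangle$, which proves (C3).

\section{Proof of Lemma \ref{lemFactor}}
\label{appFactor}

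We may assume that at the end of the protocol each party queries its unused boxes with a fixed input and ignores the outputs. An execution is described by $z^n$, by $\omega$, and by the private records of the two parties. A record lists the queries of that party, their order, the outputs and the final key. The probability of an execution is a product of the following factors:
\begin{itemize}
\item The probability of the value of $K_0$.
\item The conditional probabilities of Alice's choices, which depend only on $\omega$ and her record.
\item The conditional probabilities of Bob's choices, which depend only on $\omega$ and his record.
\item For each box $l$, the probability of the label $z_l$ and the conditional probabilities of its two outputs.
\end{itemize}
The party who queries box $l$ first receives an output from its marginal distribution, and the other party receives an output from the corresponding conditional distribution. Since $p_{z_l}$ is no-signaling, the factors of box $l$ multiply to $p_{z_l}(s_l,t_l)$ in either order.

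Let $f_{\omega,i}(s^n)$ be the sum of the product of the first two kinds of factors over all records of Alice with events $s^n$ and key $i$. Let $g_{\omega,j}(t^n)$ be the corresponding sum of the third kind of factors over the records of Bob. Summing over both records gives the stated formula.

\begin{thebibliography}{99}

\bibitem{Ekert}
A.~K. Ekert, ``Quantum cryptography based on Bell's theorem,'' \emph{Phys. Rev. Lett.}, vol.~67, pp. 661--663, 1991.

\bibitem{BHK}
J.~Barrett, L.~Hardy, and A.~Kent, ``No signaling and quantum key distribution,'' \emph{Phys. Rev. Lett.}, vol.~95, 010503, 2005.

\bibitem{AcinDI}
A.~Ac\'in, N.~Brunner, N.~Gisin, S.~Massar, S.~Pironio, and V.~Scarani, ``Device-independent security of quantum cryptography against collective attacks,'' \emph{Phys. Rev. Lett.}, vol.~98, 230501, 2007.

\bibitem{WBC}
L.~Wooltorton, P.~Brown, and R.~Colbeck, ``Device-independent quantum key distribution with arbitrarily small nonlocality,'' \emph{Phys. Rev. Lett.}, vol.~132, 210802, 2024.

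\bibitem{FarkasSmall}
M.~Farkas, ``Unbounded device-independent quantum key rates from arbitrarily small nonlocality,'' \emph{Phys. Rev. Lett.}, vol.~132, 210803, 2024.

\bibitem{KWW}
E.~Kaur, M.~M. Wilde, and A.~Winter, ``Fundamental limits on key rates in device-independent quantum key distribution,'' \emph{New J. Phys.}, vol.~22, 023039, 2020.

\bibitem{AFL}
R.~Arnon-Friedman and F.~Leditzky, ``Upper bounds on device-independent quantum key distribution rates and a revised Peres conjecture,'' \emph{IEEE Trans. Inf. Theory}, vol.~67, no.~10, 2021.

\bibitem{CFH}
M.~Christandl, R.~Ferrara, and K.~Horodecki, ``Upper bounds on device-independent quantum key distribution,'' \emph{Phys. Rev. Lett.}, vol.~126, 160501, 2021.

\bibitem{Farkas}
M.~Farkas, M.~Balanz\'o-Juand\'o, K.~{\L}ukanowski, J.~Ko{\l}ody\'nski, and A.~Ac\'in, ``Bell nonlocality is not sufficient for the security of standard device-independent quantum key distribution protocols,'' \emph{Phys. Rev. Lett.}, vol.~127, 050503, 2021.

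\bibitem{AGM}
A.~Ac\'in, N.~Gisin, and L.~Masanes, ``From Bell's theorem to secure quantum key distribution,'' \emph{Phys. Rev. Lett.}, vol.~97, 120405, 2006.

\bibitem{Scarani}
V.~Scarani, N.~Gisin, N.~Brunner, L.~Masanes, S.~Pino, and A.~Ac\'in, ``Secrecy extraction from no-signaling correlations,'' \emph{Phys. Rev. A}, vol.~74, 042339, 2006.

\bibitem{PGR}
J.~Pauwels, N.~Gisin, and R.~Renner, ``Bipartite bound information exists,'' \emph{arXiv:2607.25838}, 2026.

\bibitem{GGK}
A.~Gohari, O.~G\"unl\"u, and G.~Kramer, ``Coding for positive rate in the source model key agreement problem,'' \emph{IEEE Trans. Inf. Theory}, vol.~66, no.~10, 2020.

\bibitem{OpenAI}
OpenAI, ``Entanglement with zero distillable secret key in local dimension ten,'' preprint, github.com/openai/math, September 2026.

\bibitem{DBH}
S.~Das, S.~B\"auml, and K.~Horodecki, ``The composition of any two PPT channels is key breaking,'' \emph{arXiv:2612.02372}, 2026.

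\bibitem{MasanesDist}
L.~Masanes, ``Asymptotic violation of Bell inequalities and distillability,'' \emph{Phys. Rev. Lett.}, vol.~97, 050503, 2006.

\bibitem{NasserRenes}
R.~Nasser and J.~M. Renes, ``Polar codes for arbitrary classical-quantum channels and arbitrary cq-MACs,'' arXiv preprint, January 2017; \emph{IEEE Trans. Inf. Theory}, vol.~64, no.~11, 2018.

\bibitem{OW}
A.~Orlitsky and A.~Wigderson, ``Secrecy enhancement via public discussion,'' in \emph{Proc. IEEE Int. Symp. Inf. Theory}, 1993.

\bibitem{Matsumoto}
K.~Matsumoto, ``Reverse test and quantum analogue of classical fidelity and generalized fidelity,'' \emph{arXiv:1006.0302}, 2010.

\bibitem{ZhuWang}
C.~Zhu and X.~Wang, ``Quantum incapacity from observable shadows,'' \emph{arXiv:2607.24693}, 2026.

\bibitem{Hirche}
C.~Hirche, ``Quantum estimation, channel orders, and private capacity,'' \emph{arXiv:2610.03706}, 2026.

\bibitem{PironioLift}
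S.~Pironio, ``Lifting Bell inequalities,'' \emph{J. Math. Phys.}, vol.~46, 062112, 2005.

\bibitem{Bhatia}
R.~Bhatia, \emph{Positive Definite Matrices}. Princeton University Press, 2007.

\bibitem{Schwonnek}
R.~Schwonnek \emph{et al.}, ``Device-independent quantum key distribution with random key basis,'' \emph{Nat. Commun.}, vol.~12, 2880, 2021.

\bibitem{CGLMP}
D.~Collins, N.~Gisin, N.~Linden, S.~Massar, and S.~Popescu, ``Bell inequalities for arbitrarily high-dimensional systems,'' \emph{Phys. Rev. Lett.}, vol.~88, 040404, 2002.

\bibitem{MasanesFacet}
L.~Masanes, ``Tight Bell inequality for $d$-outcome measurements correlations,'' \emph{Quantum Inf. Comput.}, vol.~3, pp. 345--358, 2003.

\bibitem{PironioAll}
S.~Pironio, ``All Clauser--Horne--Shimony--Holt polytopes,'' \emph{J. Phys. A}, vol.~47, 424020, 2014.

\end{thebibliography}
\end{document}
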